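\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\onto}{\twoheadrightarrow}

\begin{document}
\title{Tame fundamental groups of curves with many marked points and anabelian geometry in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

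\begin{abstract}
We determine the countably based quotients of the tame fundamental group of a curve with an arbitrary infinite set of marked points, over any algebraically closed field of characteristic $p>0$. More generally, we decide which embedding problems over a finite quotient are properly solvable: all obstructions come from generalized Hasse-Witt invariants. Two consequences follow. First, a finite group $G$ is a tame Galois group over every genus $g$ curve with sufficiently many marked points, in any position, provided that the $p$-rank of the curve is at least $\dim\Hom(G,\Fp)$. Second, the birational analogue of the weak Hom-version conjecture of Hu, Yang and Zong is false. Over countable algebraically closed fields, open homomorphisms between tame Galois groups of function fields exist exactly when the $p$-rank of the source is at least that of the target.
\end{abstract}

\maketitle
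\tableofcontents

\section{Introduction}

\subsection{Quotients of tame fundamental groups}

\subsubsection{}
Let $k$ be an algebraically closed field of characteristic $p>0$, let $X$ be a smooth projective connected curve over $k$ of genus $g$ and $p$-rank $\sigma_X$, and let $D\subseteq X(k)$ be a set of $n$ points. For $n>0$, the finite quotients of the \'etale fundamental group of $X\setminus D$ are described by Abhyankar's conjecture, proved by Raynaud and Harbater \cite{R,H1}. They depend only on $(g,n)$.

For the \emph{tame} fundamental group no such description is known. Grothendieck determined the quotients of order prime to $p$ and proved that the group is topologically finitely generated \cite[XIII, Corollaire 2.12]{SGA1}. The remaining quotients depend on the moduli of $(X,D)$. Degeneration methods produce many of them for a \emph{generic} curve \cite{Sa,St}, but say little about a given curve over $\Fpbar$.

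\subsubsection{}
This dependence is the subject of anabelian geometry over algebraically closed fields. Tamagawa proved that a hyperbolic curve of genus $0$ over $\Fpbar$ is determined as a scheme by its tame fundamental group \cite{T}. Hu, Yang and Zong \cite{HYZ} proposed that open homomorphisms should also detect specialization. Their \emph{weak Hom-version conjecture} asserts, for points $q_1,q_2$ of the moduli space $M_{g,n,\Fp}$, that an open continuous homomorphism $\pi_1^{\rm t}(q_1)\to\pi_1^{\rm t}(q_2)$ exists if and only if $q_2$ lies in the closure of $q_1$. They proved it when $g=0$ and $q_1$ is closed. They also asked how the geometry of a curve is reflected in the finite quotients of its tame fundamental group \cite[\S1.4.2]{HYZ}.

\subsection{Curves with many marked points}

\subsubsection{}
We study these questions when $D$ is large. For an arbitrary subset $D\subseteq X(k)$, let $\Pi_{X,D}$ be the Galois group of the maximal extension of $k(X)$ that is unramified outside $D$ and tamely ramified over $D$. For finite $D$ this is $\pi_1^{\rm t}(X\setminus D)$. For $D=X(k)$ it is the \emph{tame Galois group} of the function field.

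\subsubsection{}
For a profinite group $\Gamma$ and a finite $\Fp[\Gamma]$-module $V$, put
\[
h(\Gamma,V):=\dim_{\Fp}H^1(\Gamma,V),\qquad \sigma(\Gamma):=h(\Gamma,\Fp).
\]
We call $\sigma(\Gamma)$ the \emph{$p$-rank} of $\Gamma$. The numbers $h(\Pi_{X,D},V)$ are the \emph{generalized Hasse-Witt invariants} of $(X,D)$. They are finite, and they do not increase when marked points are added, because a tame Galois covering of degree $p$ is \'etale. They therefore impose conditions on quotients that persist however large $D$ becomes.

\subsection{Main results}

\subsubsection{}
Our first theorem says that for infinite $D$ there are no other conditions. A profinite group is \emph{countably based} if it has countably many open subgroups.

\begin{theorem}\label{A}
Let $D\subseteq X(k)$ be any infinite set. A countably based profinite group $\Gamma$ is a quotient of $\Pi_{X,D}$ if and only if $\sigma(\Gamma)\le\sigma_X$ and every open subgroup of $\Gamma$ has finite $p$-rank.
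\end{theorem}

This is a special case of Theorem \ref{main}, which also prescribes the surjection on a finite quotient. The second condition is automatic for topologically finitely generated $\Gamma$. In general it cannot be read off from the set of finite quotients of $\Gamma$ (Remark \ref{stuck}).

\subsubsection{}
For finitely many marked points we obtain a tame analogue of Abhyankar's conjecture in a stable range. It holds for all curves and all positions of the marked points.

\begin{theorem}\label{B}
For every prime $p$, genus $g$ and finite group $G$ there is an integer $N=N(p,g,G)$ with the following property. Let $X$ be any curve of genus $g$ as above, over any algebraically closed field of characteristic $p$, and let $D$ be any finite set of at least $N$ points of $X$. Then $G$ is a quotient of $\pi_1^{\rm t}(X\setminus D)$ if and only if $\sigma(G)\le\sigma_X$.
\end{theorem}

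Thus, in this range, the $p$-rank is the only feature of $(X,D)$ that affects whether $G$ occurs.

\subsubsection{}
Theorem \ref{A} also decides when open homomorphisms exist.

\begin{theorem}\label{C}
For $i\in\{1,2\}$, let $X_i$ be a smooth projective connected curve over an algebraically closed field $k_i$ of characteristic $p$, and let $D_i\subseteq X_i(k_i)$. Suppose that $D_1$ is infinite and $D_2$ is at most countable. The following are equivalent:
\begin{enumerate}
\item there is an open continuous homomorphism $\Pi_{X_1,D_1}\to\Pi_{X_2,D_2}$;
\item there is a continuous surjection $\Pi_{X_1,D_1}\onto\Pi_{X_2,D_2}$;
\item $\sigma_{X_1}\ge\sigma_{X_2}$.
\end{enumerate}
\end{theorem}

For example, the tame Galois groups of two ordinary curves of the same genus over $\Fpbar$ always surject onto each other. Also, if $D\subseteq\mathbb{P}^1(\Fpbar)$ is infinite, then $\Pi_{\mathbb{P}^1,D}$ surjects onto the tame fundamental group of the generic curve of type $(0,n)$, for every $n$. By \cite[Theorem 1.1]{HYZ}, this never happens when $\#D=n\ge4$. So the weak Hom-version conjecture has no analogue for infinitely many marked points.

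\subsubsection{}
We explain the difficulty in Theorem \ref{A}. One would like to build a surjection onto $\Gamma$ one chief factor at a time. A factor that is not a $p$-group can be realized by adding branch points. A factor that is a $p$-group cannot: whether it can be realized is decided by the covering already constructed. An arbitrary sequence of choices may therefore be impossible to continue.

We deal with this as follows.
\begin{quote}
The invariant attached to a simple module is fixed at the step where that module first appears. Apart from the trivial module, this step has a kernel that is not a $p$-group. At such a step we solve a larger embedding problem, whose kernel is still generated by elements of order prime to $p$, and which makes all the new invariants as large as $\Gamma$ will ever need.
\end{quote}
To place the new branch points in $D$, we construct the covering with algebraically independent branch points and then specialize.

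\subsection{Some further remarks}

\subsubsection{Earlier work}
Harbater \cite{H2} and Pop \cite{P} proved that the absolute Galois group of $k(X)$ is free. Harbater \cite{H3} proved the same for the maximal extension that is tame over an affine open subset and arbitrarily ramified at infinity. Harbater and Stevenson \cite{HS} solved embedding problems with prescribed additional branch points. These results allow wild ramification. In our setting none is allowed, and $\Pi_{X,D}$ is not free when $D$ is infinite.

The degeneration in \S\ref{construction} is a standard construction from the work of Harbater, Pop, Sa\"idi and Stevenson \cite{H2,P,Sa,St}. Lemma \ref{pkernel} is essentially the criterion of Pacheco--Stevenson \cite{PS} and Borne \cite{B}; we include its short proof. We use the projectivity theorem of Esnault, Shusterman and Srinivas \cite{ESS}. To our knowledge, the control of the invariants along an infinite tower and the resulting Theorems \ref{A}--\ref{C} are new.

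\subsubsection{What is not proved}
We neither prove nor disprove the weak Hom-version conjecture for a fixed type $(g,n)$. In particular, nothing here settles the case of projective curves at non-closed points of the moduli space. We also give no explicit value of $N(p,g,G)$, and we do not know whether it can be bounded in terms of $p$, $g$ and the number of generators of $G$.

\subsection{Structure of the paper}
Section \ref{s2} treats embedding problems whose kernel is a $p$-group. Section \ref{s3} treats the other kernels and controls the invariants of the solutions. The main theorems are proved in Section \ref{s4}.

\section{Generalized Hasse-Witt invariants}\label{s2}

In this section we record the properties of $\Pi_{X,D}$ that we need, and we solve embedding problems whose kernel is a $p$-group.

\subsection{Settings}

\subsubsection{}
Homomorphisms of profinite groups and cochains are continuous. We keep $k$, $X$ and $D$ as in the introduction and write $\Pi_D:=\Pi_{X,D}$. Then
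\[
\Pi_D=\varprojlim_{T}\pi_1^{\rm t}(X\setminus T),
\]
where $T$ runs over the finite subsets of $D$. Every homomorphism from $\Pi_D$ to a finite group factors through some $\Pi_T$.

\begin{definition}
An \emph{embedding problem} for a profinite group $\Pi$ is a pair of surjections $(\alpha:\Pi\onto A,\ \beta:E\onto A)$ with $A$ finite and $E$ profinite. It is \emph{finite} if $E$ is finite, and its \emph{kernel} is $\ker\beta$. A \emph{solution} is a homomorphism $\psi:\Pi\to E$ with $\beta\psi=\alpha$. A solution is \emph{proper} if it is surjective.
\end{definition}

\subsubsection{}
If $\Pi\onto\Gamma$ is a surjection and $V$ is a finite $\Fp[\Gamma]$-module, inflation is injective on $H^1$. Hence
\begin{equation}\label{infl}
h(\Gamma,V)\le h(\Pi,V).
\end{equation}
If $H\subseteq\Gamma$ is an open normal subgroup acting trivially on $V$, we have the exact sequence
\begin{equation}\label{infres}
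0\to H^1(\Gamma/H,V)\to H^1(\Gamma,V)\to\Hom(H,V).
\end{equation}
Thus $h(\Gamma,V)$ is finite for every finite $V$ whenever all open subgroups of $\Gamma$ have finite $p$-rank.

\begin{lemma}\label{basic}\
\begin{enumerate}
\item Let $H\subseteq\Pi_D$ be an open subgroup and $Y\to X$ the corresponding covering of smooth projective curves. Then $\sigma(H)=\sigma_Y<\infty$. In particular $\sigma(\Pi_D)=\sigma_X$.
\item If $D\neq\emptyset$, every finite embedding problem for $\Pi_D$ has a solution.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $\pi_1(Y)$ is the quotient of $H$ by the closed normal subgroup generated by the inertia subgroups, and these have order prime to $p$. Therefore $\Hom(H,\Fp)=\Hom(\pi_1(Y),\Fp)$, which has dimension $\sigma_Y$.

(2) The given surjection factors through $\Pi_T$ for some finite nonempty $T\subseteq D$. The tame fundamental group of a smooth connected affine curve over $k$ is a projective profinite group \cite[Theorem 1.2]{ESS}. So there is a solution for $\Pi_T$, and hence for $\Pi_D$.
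\end{proof}

\subsection{Kernels that are $p$-groups}

\subsubsection{}
A minimal normal subgroup $V$ of a finite group $E$ that is a $p$-group is elementary abelian, and it is a simple $\Fp[E/V]$-module.

\begin{lemma}\label{pkernel}
Suppose $D\neq\emptyset$. Let $(\alpha:\Pi_D\onto A,\ \beta:E\onto A)$ be a finite embedding problem whose kernel $V$ is a minimal normal subgroup of $E$ and a $p$-group. If $h(E,V)\le h(\Pi_D,V)$, then there is a proper solution.
\end{lemma}

\begin{proof}
Let $\psi$ be a solution, which exists by Lemma \ref{basic}(2). The intersection $\psi(\Pi_D)\cap V$ is an $A$-submodule of $V$. If it equals $V$, then $\psi$ is proper. Otherwise it is zero and $\beta$ splits, so we may write $E=V\rtimes A$.

The map $(v,a)\mapsto v$ is a cocycle $E\to V$ with nonzero restriction to $V$. By \eqref{infres},
\[
h(A,V)<h(E,V)\le h(\Pi_D,V).
\]
Applying \eqref{infres} to $\Pi_D$, we find a cocycle $c:\Pi_D\to V$ with nonzero restriction to $\ker\alpha$. Then $\gamma\mapsto(c(\gamma),\alpha(\gamma))$ is a solution. It maps $\ker\alpha$ onto a nonzero $A$-submodule of $V$, hence onto $V$. So it is proper.
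\end{proof}

\section{Coverings with prescribed branch points}\label{s3}

In this section we solve embedding problems whose kernel is generated by elements of order prime to $p$, with all branch points in a given infinite set. We then show that the solutions can be chosen with large generalized Hasse-Witt invariants.

\subsection{Families of coverings}

\subsubsection{}
Let $G$ be a finite group and $C$ a smooth projective geometrically connected curve over a field of characteristic $p$. A \emph{tame $G$-covering} of $C$ is a finite $G$-invariant morphism $Z\to C$ from a smooth projective curve with an action of $G$, such that $Z\to C$ is a $G$-torsor over a dense open subset and no element of order $p$ has a geometric fixed point. We do not require $Z$ to be connected.

Over $k$, the tame $G$-coverings of $X$ unramified outside $D$ correspond to the conjugacy classes of homomorphisms $\Pi_D\to G$. Connected coverings correspond to surjections.

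\begin{lemma}\label{spread}
Let $F/k_0$ be an extension of fields of characteristic $p$, and $B\subseteq F$ a finitely generated $k_0$-subalgebra. Let $\cX\to\Spec B$ be a smooth projective curve with geometrically connected fibres and with sections $x_1,\dots,x_r$. Let $Z\to\cX_F$ be a geometrically connected tame $G$-covering unramified outside the $x_j$.

After replacing $B$ by a larger finitely generated subalgebra of $F$, the covering extends to a morphism $\cZ\to\cX$ whose geometric fibres are connected tame $G$-coverings unramified outside the $x_j$.

Suppose in addition that $M$ is a normal subgroup of $G$, that $\cY$ is a $G/M$-torsor over $\cX^\circ:=\cX\setminus\bigcup_jx_j$, and that $Z/M\cong\cY_F$ over $\cX^\circ_F$. Then we may also arrange that $\cZ/M\cong\cY$ over $\cX^\circ$.
\end{lemma}

\begin{proof}
Write $F$ as the union of its finitely generated $B$-subalgebras and apply the limit theorems of \cite[\S\S8, 9, 17]{EGA}. The curve, the action, the morphism and the isomorphism of torsors descend to one such subalgebra. After enlarging it, the following hold: $\cZ$ is smooth and projective with geometrically connected fibres; $\cZ\to\cX$ is finite and is a $G$-torsor over $\cX^\circ$; and the fixed scheme of each element of order $p$ is empty. These properties pass to all geometric fibres.
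\end{proof}

\subsubsection{}\label{lifting}
We recall the deformation theorem for tame coverings. Put $R:=k[[t]]$. Let $\cX\to\Spec R$ be a flat projective curve with reduced nodal special fibre $\cX_0$, and let $\cD$ be a disjoint union of sections contained in the smooth locus.

A \emph{tame $G$-covering of $(\cX,\cD)$} is a finite morphism with an action of $G$ that is a $G$-torsor outside $\cD$ and is, \'etale locally along $\cD$, induced from a Kummer covering $w^e=z$. Here $z$ is a local equation of $\cD$ and $p\nmid e$. The same definition applies to $(\cX_0,\cD_0)$. The theorem is:
\begin{quote}
Restriction to the special fibre is an equivalence from the category of tame $G$-coverings of $(\cX,\cD)$ to that of $(\cX_0,\cD_0)$.
\end{quote}
This is the case of the deformation theory of admissible coverings in which the covering is \'etale over the nodes \cite{W}. (\'Etale coverings and Kummer coverings lift uniquely to each infinitesimal neighbourhood, and the resulting formal covering is algebraic by Grothendieck's existence theorem.) The local description also shows that the quotient by a normal subgroup of $G$ is again a tame covering, and that its formation commutes with restriction to $\cX_0$.

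\subsection{Kernels generated by elements of order prime to $p$}\label{construction}

\begin{proposition}\label{pprime}
Suppose that $D$ is infinite. Let $(\alpha:\Pi_D\onto A,\ \beta:E\onto A)$ be a finite embedding problem whose kernel $M$ is generated by elements of order prime to $p$. Then there is a proper solution.
\end{proposition}

\begin{proof}
Let $\psi:\Pi_D\to E$ be a solution, and let $T\subseteq D$ be a finite set such that $\psi$ factors through $\Pi_T$. Let $Z_0\to X$ be the tame $E$-covering defined by $\psi$. Then $Y:=Z_0/M$ is the connected $A$-covering defined by $\alpha$. Choose generators $g_1,\dots,g_r$ of $M$ of order prime to $p$. Together with $\psi(\Pi_D)$, they generate $E$.

\medskip
{\bf Step 1}: We construct a degeneration with generic marked points.

Put $F:=k((t))$. Choose distinct points $y_1,\dots,y_r\in X(k)\setminus T$, and for each $j$ a rational function $z_j$ that is a local parameter at $y_j$. The field $F$ has infinite transcendence degree over $k$. So we can choose $a_j,b_j\in R$ with $a_j(0)\neq b_j(0)$ such that the $2r$ elements $ta_j,tb_j$ are algebraically independent over $k$.

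Let $\xi_j,\xi_j'\in X(R)$ be the points that reduce to $y_j$ and satisfy $z_j(\xi_j)=ta_j$ and $z_j(\xi_j')=tb_j$. By algebraic independence, the point
\[
\xi:=(\xi_1,\xi_1',\dots,\xi_r,\xi_r')\in X^{2r}(F)
\]
lies over the generic point of $X^{2r}$.

Let $\cX$ be the blow-up of $X_R$ at the points $y_1,\dots,y_r$ of its special fibre. Then $\cX_0$ is the reduced nodal curve obtained by attaching a projective line $P_j$ to $X$ at each $y_j$. The sections $\xi_j$ and $\xi_j'$ meet $P_j$ in two distinct points, both different from the node. Let $\cD$ be the union of these sections and of the constant sections given by $T$.

\medskip
{\bf Step 2}: We construct a connected covering of $\cX_0$.

The order of $g_j$ is prime to $p$, so $P_j$ has a connected cyclic covering with group $\langle g_j\rangle$ that is unramified outside its two marked points. Let $W_j\to P_j$ be the induced $E$-covering.

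Choose a connected component $Z_0^\circ$ of $Z_0$ with stabilizer $\psi(\Pi_D)$, and a component $W_j^\circ$ of $W_j$ with stabilizer $\langle g_j\rangle$. The fibres of $Z_0$ and $W_j$ over the node $y_j$ are $E$-torsors. Identify them equivariantly so that a point of $Z_0^\circ$ is matched with a point of $W_j^\circ$. This gives a tame $E$-covering $\cZ_0$ of $(\cX_0,\cD_0)$.

The group $E$ permutes the connected components of $\cZ_0$ transitively. The stabilizer of the one containing $Z_0^\circ$ contains $\psi(\Pi_D)$ and all the $g_j$, so it is $E$. Hence $\cZ_0$ is connected.

\medskip
{\bf Step 3}: We lift the covering.

By \ref{lifting}, $\cZ_0$ lifts to a tame $E$-covering $\cZ$ of $(\cX,\cD)$. The scheme $\cZ$ is proper and flat over $R$, and its special fibre is reduced and connected. By semicontinuity, $H^0(\cZ_F,\mathcal{O})=F$. Thus $\cZ_F\to X_F$ is a geometrically connected tame $E$-covering, unramified outside $T$ and the points $\xi_j,\xi_j'$.

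We claim that $\cZ_F/M\cong Y_F$ as $A$-coverings. Let $\cY\to\cX$ be the pull-back of $Y_R\to X_R$. Both $\cZ_0/M$ and the special fibre of $\cY$ restrict to $Y$ over $X$. Both are trivial over each $P_j$; for the first this holds because $g_j\in M$. Since $P_j$ meets the rest of $\cX_0$ in a single point, the isomorphism over $X$ extends over $\cX_0$. By \ref{lifting} it lifts to an isomorphism $\cZ/M\cong\cY$, which proves the claim.

\medskip
{\bf Step 4}: We specialize the branch points into $D$.

By Lemma \ref{spread}, the point $\xi$, the covering $\cZ_F$ and the isomorphism of Step 3 spread out over a finitely generated $k$-subalgebra $B\subseteq F$. By Step 1, the morphism $\Spec B\to X^{2r}$ is dominant, so its image contains a dense open subset $\Omega$. Since $D$ is infinite, $D^{2r}$ is Zariski dense in $X^{2r}$. Choose a point of $D^{2r}\cap\Omega$ and a $k$-point of $\Spec B$ above it.

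The fibre at this point is a connected tame $E$-covering of $X$, unramified outside $D$, whose quotient by $M$ is isomorphic to $Y$. It defines a surjection $\psi':\Pi_D\onto E$ such that $\beta\psi'$ is conjugate to $\alpha$. After conjugating $\psi'$ by an element of $E$, we have $\beta\psi'=\alpha$.
\end{proof}

\subsection{Solutions with large invariants}

\subsubsection{}
The next proposition supplies the inequalities that Lemma \ref{pkernel} will require at later steps.

\begin{proposition}\label{boost}
Suppose that $D$ is infinite. Let $(\alpha:\Pi_D\onto A,\ \beta:E\onto A)$ be a finite embedding problem whose kernel $M$ is generated by elements of order prime to $p$, and let $m\ge0$ be an integer. There is a proper solution $\psi$ with the following property: for every simple $\Fp[E]$-module $V$ on which $M$ acts nontrivially,
\[
h(\Pi_D,V)\ge m,
\]
where $\Pi_D$ acts on $V$ through $\psi$.
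\end{proposition}

\begin{proof}
Let $V_1,\dots,V_s$ represent the finitely many isomorphism classes of such modules. Put
\[
W:=\bigoplus_{i=1}^sV_i^{\oplus m},\qquad E':=W\rtimes E.
\]
The surjection $E'\onto E\onto A$ has kernel $M':=W\rtimes M$.

Let $M''$ be the subgroup of $M'$ generated by all its elements of order prime to $p$. It is normal in $M'$ and contains $M$, so it contains $[W,M]$. Since $M$ is normal in $E$, each $[V_i,M]$ is an $E$-submodule of $V_i$. It is nonzero by the choice of $V_i$, so it equals $V_i$. Hence $[W,M]=W$ and $M''=M'$.

Proposition \ref{pprime} therefore gives a surjection $\psi':\Pi_D\onto E'$ lifting $\alpha$. Let $\psi$ be its composite with $E'\onto E$.

For each $\lambda\in\Hom_E(W,V_i)$, the map $(w,e)\mapsto\lambda(w)$ is a cocycle $E'\to V_i$ with restriction $\lambda$ to $W$. Coboundaries vanish on $W$, since $W$ acts trivially on $V_i$. Using \eqref{infl}, we obtain
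\[
h(\Pi_D,V_i)\ge h(E',V_i)\ge\dim_{\Fp}\Hom_E(W,V_i)\ge m.\qedhere
\]
\end{proof}

\section{Main theorems}\label{s4}

\subsection{The first main theorem}

In this subsection we decide which embedding problems for $\Pi_D$ have proper solutions.

\begin{theorem}\label{main}
Let $D\subseteq X(k)$ be infinite. Let $(\alpha:\Pi_D\onto A,\ \beta:\Gamma\onto A)$ be an embedding problem with $\Gamma$ countably based. It has a proper solution if and only if both of the following hold:
\begin{itemize}
\item[(a)] every open subgroup of $\Gamma$ has finite $p$-rank;
\item[(b)] $h(\Gamma,V)\le h(\Pi_D,V)$ for every simple $\Fp[A]$-module $V$.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose that there is a proper solution. Every open subgroup of $\Gamma$ is then a quotient of an open subgroup of $\Pi_D$, so (a) follows from Lemma \ref{basic}(1). Condition (b) is \eqref{infl}.

Conversely, assume (a) and (b). Since $\Gamma$ is countably based, there is a finite or infinite chain
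\[
\ker\beta=N_0\supset N_1\supset N_2\supset\cdots
\]
of open normal subgroups of $\Gamma$ with trivial intersection. Refining it, we may assume that $N_i/N_{i+1}$ is a minimal normal subgroup of $\Gamma/N_{i+1}$ for every $i$. Put $A_i:=\Gamma/N_i$. We construct compatible surjections $\alpha_i:\Pi_D\onto A_i$, with $\alpha_0=\alpha$, such that
\begin{equation}\tag{$*_i$}
h(\Gamma,V)\le h(\Pi_D,V)\quad\text{for every simple $\Fp[A_i]$-module $V$,}
\end{equation}
where $\Pi_D$ acts through $\alpha_i$. Condition $(*_0)$ is (b).

Suppose that $\alpha_i$ has been constructed, and put $M:=N_i/N_{i+1}$. Whichever lift $\alpha_{i+1}$ we choose, $(*_i)$ gives the required inequality for the simple $\Fp[A_{i+1}]$-modules on which $M$ acts trivially.

\medskip
{\bf Case 1}: $M$ is a $p$-group. Then $M$ is a simple $\Fp[A_i]$-module. By \eqref{infl} and $(*_i)$,
\[
h(A_{i+1},M)\le h(\Gamma,M)\le h(\Pi_D,M).
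\]
Lemma \ref{pkernel} gives a surjection $\alpha_{i+1}$ lifting $\alpha_i$. A normal $p$-subgroup acts trivially on every simple module in characteristic $p$, so $(*_{i+1})$ holds.

\medskip
{\bf Case 2}: $M$ is not a $p$-group. The elements of $M$ of order prime to $p$ generate a nontrivial characteristic subgroup of $M$. By minimality, this subgroup is $M$.

There are finitely many simple $\Fp[A_{i+1}]$-modules $V$ up to isomorphism, and each $h(\Gamma,V)$ is finite by (a) and \eqref{infres}. Let $m$ be the largest of these numbers. Proposition \ref{boost} gives a surjection $\alpha_{i+1}$ lifting $\alpha_i$ such that $h(\Pi_D,V)\ge m\ge h(\Gamma,V)$ whenever $M$ acts nontrivially on $V$. Thus $(*_{i+1})$ holds.

\medskip
The $\alpha_i$ define a homomorphism $\Pi_D\to\varprojlim_iA_i=\Gamma$ lifting $\alpha$. Its image is compact and dense, so it is a proper solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
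Take $A=1$ in Theorem \ref{main}. The only simple module is $\Fp$, and $\sigma(\Pi_D)=\sigma_X$ by Lemma \ref{basic}(1).
\end{proof}

\begin{remark}\label{stuck}
Suppose that $p$ is odd, $X=\mathbb{P}^1$ and $D=X(k)$. Let $\Gamma:=\Fp^{\mathbb{N}}\rtimes\ZZ/2\ZZ$, where the involution acts by $-1$. Every finite quotient of $\Gamma$ is generated by involutions, so it is a quotient of $\Pi_D$. But $\Gamma$ is not a quotient of $\Pi_D$, because it violates (a).

Condition (b) is also restrictive. A double covering of $\mathbb{P}^1$ by a supersingular elliptic curve is not dominated by any tame Galois covering with dihedral group of order $2p$, although such dihedral coverings exist.
\end{remark}

\subsection{The second main theorem}

In this subsection we pass from infinite sets of marked points to large finite sets.

\begin{proof}[Proof of Theorem \ref{B}]
The condition $\sigma(G)\le\sigma_X$ is necessary by \eqref{infl} and Lemma \ref{basic}(1). Suppose that no integer $N$ makes it sufficient. Then for each $i\ge1$ there is a curve $X_i$ of genus $g$ over an algebraically closed field $k_i$ of characteristic $p$, with a finite set $D_i$ of at least $i$ points, such that $\sigma_{X_i}\ge\sigma(G)$ and $G$ is not a quotient of $\Pi_{X_i,D_i}$.

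Choose an $\Fp$-scheme $H$ of finite type and a smooth projective family $\mathcal{C}\to H$ of curves of genus $g$ such that every such curve over an algebraically closed field of characteristic $p$ is a fibre. For $g\ge2$, a smooth atlas of the moduli stack will do. For $g=1$ use the stack of elliptic curves, and for $g=0$ take $H=\Spec\Fp$. Write $X_i=\mathcal{C}_{u_i}$ with $u_i\in H(k_i)$.

Fix a nonprincipal ultrafilter on the set of indices, and let $k$ be the ultraproduct of the $k_i$. It is an algebraically closed field of characteristic $p$. For every $\Fp$-scheme $S$ of finite type, $S(k)$ is the ultraproduct of the sets $S(k_i)$, functorially in $S$. In particular the $u_i$ define a point $u\in H(k)$. Put $X:=\mathcal{C}_u$.

The ultraproduct $D$ of the sets $D_i$ is an infinite subset of $X(k)$. The locus in $H$ where the $p$-rank is at least $\sigma(G)$ is open and contains every $u_i$, so it contains $u$. By Theorem \ref{A}, $X$ has a connected tame $G$-covering unramified outside finitely many points $x_1,\dots,x_r\in D$. Represent $x_j$ by a sequence of points $x_{j,i}\in D_i$.

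By Lemma \ref{spread}, the point $u$, the points $x_j$ and the covering spread out over a finitely generated $\Fp$-subalgebra $B\subseteq k$. The inclusion $B\hookrightarrow k$ is a $k$-point of $\Spec B$, so it is represented by points $b_i\in(\Spec B)(k_i)$. For all $i$ in some member of the ultrafilter, $b_i$ lies over $(u_i,x_{1,i},\dots,x_{r,i})$. The fibre at such a $b_i$ is a connected tame $G$-covering of $X_i$ unramified outside $D_i$. This contradicts the choice of $(X_i,D_i)$.
\end{proof}

\subsubsection{}
Following \cite[\S2.2]{HYZ}, let $U_G$ be the set of points $q$ of the moduli space of smooth pointed stable curves of type $(g,n)$ for which $G$ is a quotient of $\pi_1^{\rm t}(q)$.

\begin{corollary}
Fix $p$, $g$ and an integer $m$. For all sufficiently large $n$ and every group $G$ of order at most $m$, the set $U_G$ is the locus of curves of $p$-rank at least $\sigma(G)$. In particular, two curves of type $(g,n)$ with equal $p$-rank then have the same tame Galois groups of order at most $m$.
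\end{corollary}

\begin{proof}
Apply Theorem \ref{B} to each of the finitely many groups of order at most $m$.
\end{proof}

\subsection{The third main theorem}

In this subsection we apply Theorem \ref{main} to homomorphisms between tame fundamental groups.

\begin{proof}[Proof of Theorem \ref{C}]
The group $\Pi_{X_2,D_2}$ is an inverse limit of countably many topologically finitely generated groups, so it is countably based. By Lemma \ref{basic}(1), it has $p$-rank $\sigma_{X_2}$ and all its open subgroups have finite $p$-rank. Hence (3) implies (2) by Theorem \ref{A}. Clearly (2) implies (1).

Assume (1). The image of the homomorphism is an open subgroup, corresponding to a finite covering $Y\to X_2$. By \eqref{infl} and Lemma \ref{basic}(1), we have $\sigma_{X_1}\ge\sigma_Y$. The Jacobian of $X_2$ is an isogeny factor of that of $Y$, so $\sigma_Y\ge\sigma_{X_2}$. This proves (3).
\end{proof}

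\subsubsection{}
Finally, a surjection need not be geometric even if it agrees with the identity on a finite quotient as large as we please.

\begin{corollary}
Let $D\subseteq X(k)$ be countably infinite, and let $N\subseteq\Pi_D$ be an open normal subgroup. There is a surjective endomorphism of $\Pi_D$ that is not injective and induces the identity on $\Pi_D/N$.
\end{corollary}

\begin{proof}
Choose a prime $\ell\neq p$, and put $\Gamma:=\Pi_D\times\ZZ/\ell\ZZ$ and $A:=\Pi_D/N$. Let $\alpha:\Pi_D\onto A$ be the quotient map, and let $\beta$ be the composite of $\alpha$ with the projection $\Gamma\onto\Pi_D$.

The group $\Gamma$ is countably based. It contains $\Pi_D$ as an open normal subgroup, so it satisfies (a) by Lemma \ref{basic}(1) and \eqref{infres}. Since $\ell\neq p$, we have $h(\Gamma,V)=h(\Pi_D,V)$ for every finite $\Fp[A]$-module $V$, so (b) holds. Theorem \ref{main} gives a proper solution $\Pi_D\onto\Gamma$. Its composite with the projection $\Gamma\onto\Pi_D$ has the required properties.
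\end{proof}

\end{document}
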